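\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|#1\|}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\H{\mathcal H}\def\V{\mathcal V}\def\W{\mathcal W}\def\RR{\mathcal R}
\def\<{\langle}\def\>{\rangle}\def\ep{\varepsilon}
\def\loc{\mathrm{loc}}
\def\dist{\operatorname{dist}}\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title{Uniform Sobolev estimates for Schr\"odinger operators\\ with large weak-$L^{n/2}$ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

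\begin{document}
\maketitle

\begin{abstract}
Let $n\ge3$ and let $V\in L^{n/2,\infty}(\R^n)$ be real. We prove that the uniform Sobolev inequality of Kenig, Ruiz and Sogge holds for $-\Delta+V$ if and only if $-\Delta+V\ge-\delta\Delta$ for some $\delta>0$. The constant depends on $V$ only through its norm and $\delta$, and the range of exponents is optimal. Operators with negative spectrum are also treated. The main step is to exclude positive eigenvalues and resonances for large potentials in $L^{n/2,\infty}$. All admissible Strichartz estimates follow.
\end{abstract}

\section{Introduction and main results}

This paper is concerned with $L^p$-$L^q$ bounds, uniform in the spectral parameter, for the resolvent of $H=-\Delta+V$ on $\R^n$, $n\ge3$. Mizutani \cite{Miz} proved such bounds for real $V$ in $L^{n/2,\infty}_0$, the closure of $C_0^\infty$ in the weak Lebesgue space $L^{n/2,\infty}$, away from an exceptional set of eigenvalues and resonances. Here we treat the whole space $L^{n/2,\infty}$, and we show that the exceptional set has no positive part.

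We begin with the free case. For $0<\mu\le1/2$, let $\RR_\mu$ be the set of pairs $(p,q)$ with
\[
\frac2{n+1}\le\frac1p-\frac1q\le\frac2n,\qquad
\frac{2n}{n+2+2\mu}<p<\frac{2n}{n+1},\qquad
\frac{2n}{n-1}<q<\frac{2n}{n-2-2\mu}.
\]
The next result is due to Kenig--Ruiz--Sogge \cite{KRS}, Kato--Yajima \cite{KaYa} and Guti\'errez \cite{Gut}; see \cite[Proposition 1.1]{Miz} for the Lorentz form.

\begin{proposition}\label{free}
If $(p,q)\in\RR_{1/2}$, then $R_0(z)=(-\Delta-z)^{-1}$ satisfies
\[
\norm{R_0(z)f}_{L^{q,2}}\le C|z|^{\frac n2(\frac1p-\frac1q)-1}\norm f_{L^{p,2}},\qquad z\in\C\setminus[0,\infty).
\]
The same bound holds for the boundary values $R_0(\lambda\pm i0)$, $\lambda>0$.
\end{proposition}

Extensions to large potentials have come from two methods. The first is Fredholm theory, used in \cite{GoSc,IoSc,HYZ,Miz}. It needs $R_0(z)V$ to be compact, which fails for $V=|x|^{-2}$. The second is the multiplier method, used in \cite{BPST,BoMi,MZZ}. It allows inverse-square singularities, but it requires a repulsivity condition on $x\cdot\nabla V$ or exact homogeneity. For $V=a|x|^{-2}$ one can also use wave operators \cite{MSZ}. Duyckaerts \cite{Duy1} obtained truncated $L^2$ resolvent bounds for finitely many inverse-square poles. To our knowledge, uniform Sobolev estimates were not known even for all potentials with $0\le V\le C|x|^{-2}$.

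Our goal is to dispense with both compactness and repulsivity. Coercivity of the quadratic form turns out to be all that is needed.

\medskip\noindent{\it Notation.}
We write $\norm\cdot_p$ for the $L^p$ norm, $\H^s$ and $\dot\H^s$ for the $L^2$-Sobolev spaces, and $\W^{s,p}$ for the Bessel potential spaces. The space $L^{n/2,\infty}$ is normed by $\sup_U|U|^{2/n-1}\int_U|V|$. As in \cite{Miz}, we put
\[
p_s=\frac{2n}{n+2(2-s)},\qquad q_s=\frac{2n}{n-2s}.
\]
We also put $p_*=\frac{2(n+1)}{n+3}$, $q_*=\frac{2(n+1)}{n-1}$ and $r_*=\frac{n+1}2$, so that $1/p_*=1/r_*+1/q_*$. We use freely that $\dot\H^1\subset L^{q_1,2}$ and that $V\in L^{n/2,\infty}$ multiplies $L^{q_s,2}$ into $L^{p_s,2}$ for $1/2<s<3/2$.

\subsection{Main results}

For $M>0$, $0<\delta\le1$ and $\kappa\ge0$, let $\V(M,\delta,\kappa)$ be the set of real $V$ with $\norm V_{L^{n/2,\infty}}\le M$ and
\begin{equation}\label{coer}
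\int\big(|\nabla u|^2+V|u|^2\big)\,dx\ge\delta\norm{\nabla u}_2^2-\kappa\norm u_2^2,\qquad u\in C_0^\infty.
\end{equation}
A real $V\in L^{n/2,\infty}$ lies in one of these classes exactly when the form on the left is bounded below and closed on $\H^1$. We denote the associated self-adjoint operator by $H$ and its resolvent by $R(z)$. We call $V$ {\it subcritical} if \eqref{coer} holds with $\kappa=0$ and some $\delta>0$. Every nonnegative potential is subcritical with $\delta=1$.

\begin{theorem}\label{iff}
Let $V\in L^{n/2,\infty}$ be real. The inequality
\begin{equation}\label{KRS}
\norm u_{L^{\frac{2n}{n-2},2}}\le C\norm{(-\Delta+V-z)u}_{L^{\frac{2n}{n+2},2}},\qquad u\in C_0^\infty,\ z\in\C,
\end{equation}
holds for some $C$ if and only if $V$ is subcritical. For $V\in\V(M,\delta,0)$ one can take $C=C(n,M,\delta)$.
\end{theorem}

The sufficiency is a special case of the following theorem, which is our main result. Set
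\[
\mu(\delta)=\min\Big\{\frac12,\frac{n-2}2\sqrt\delta\Big\},\qquad
\Sigma=\{0\}\cup\big(\sigma(H)\cap(-\infty,0)\big).
\]

\begin{theorem}\label{main}
Let $V\in\V(M,\delta,\kappa)$, $(p,q)\in\RR_{\mu(\delta)}$ and $\ep>0$. Then
\begin{equation}\label{est}
\norm{R(z)f}_{L^{q,2}}\le C|z|^{\frac n2(\frac1p-\frac1q)-1}\norm f_{L^{p,2}}
\end{equation}
for all $z\in\C\setminus[0,\infty)$ with $\dist(z,\Sigma)\ge\ep\kappa$, where $C=C(n,p,q,M,\delta,\ep)$. In particular, if $\kappa=0$, then \eqref{est} holds on all of $\C\setminus[0,\infty)$ with $C=C(n,p,q,M,\delta)$.
\end{theorem}

Since $p<2<q$, \eqref{est} implies the corresponding $L^p$-$L^q$ bound. Nonnegative potentials of any size thus have the full free range $\RR_{1/2}$. We also obtain the limiting absorption principle, and a description of the exact range for an individual subcritical potential.

\begin{corollary}\label{cor}
Let $V\in\V(M,\delta,\kappa)$.
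\begin{itemize}
\item[\rm(1)] For $\lambda>0$ and $(p,q)\in\RR_{\mu(\delta)}$, the limits $R(\lambda\pm i0):L^{p,2}\to L^{q,2}$ exist in the weak operator topology, and they satisfy \eqref{est} for $\lambda\ge\ep\kappa$. The spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous.
\item[\rm(2)] If $\kappa=0$ and $(p,q)\in\RR_{1/2}$, then \eqref{est} holds uniformly on $\C\setminus[0,\infty)$ if and only if it holds uniformly on $(-\infty,0)$.
\end{itemize}
\end{corollary}

When $\kappa>0$, Theorem \ref{main} omits a neighbourhood of zero. The next theorem decides when this is necessary.

\begin{theorem}\label{zero}
Let $V\in\V(M,\delta,\kappa)$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] For some $\ep>0$, $H$ has no spectrum in $(-\ep,0)$, and \eqref{est} with $(p,q)=(p_1,q_1)$ holds uniformly for $|z|<\ep$, $z\notin[0,\infty)$.
\item[\rm(b)] The equation $-\Delta u+Vu=0$ has no nonzero solution in $\dot\H^1$, and $-\Delta+V+W\ge-\delta_0\Delta$ for some $\delta_0\in(0,1]$ and some bounded, compactly supported $W\ge0$.
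\end{itemize}
In this case $H$ has finitely many negative eigenvalues. For $(p,q)\in\RR_{\mu(\delta_0)}$, \eqref{est} then holds uniformly for $z\notin[0,\infty)$ outside any neighbourhood of these eigenvalues.
\end{theorem}

The proofs rest on a uniqueness theorem.

\begin{theorem}\label{unique}
Let $V\in\V(M,\delta,\kappa)$.
\begin{itemize}
\item[\rm(1)] If $\lambda\ge0$, $u\in\H^1_\loc$ solves $(-\Delta+V)u=\lambda u$, and $e^{A|x|}u\in L^2$ for all $A$, then $u=0$.
\item[\rm(2)] If $\lambda>0$, then $\lambda$ is not an eigenvalue of $H$, and $u=-R_0(\lambda\pm i0)Vu$ has no nonzero solution in $L^{q_1,2}$.
\end{itemize}
\end{theorem}

\begin{remark}
If the negative part of $V$ lies in $L_0^{n/2,\infty}$, then the second condition in (b) holds for every $\delta_0<1$, and the sets $\RR_{\mu(\delta_0)}$ exhaust $\RR_{1/2}$. So Theorems \ref{main} and \ref{zero} contain the main theorem of \cite{Miz}. They improve it in three ways: the potential need not lie in $L_0^{n/2,\infty}$, no positive energy is excluded, and the constant in Theorem \ref{main} is uniform over $\V(M,\delta,\kappa)$. In \cite{Miz}, positive exceptional energies are ruled out when $V\in L^{n/2}$.

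Our constant comes from a compactness argument and is not explicit. Effective $L^2$ bounds for short-range potentials are given in \cite{RoTa}.
\end{remark}

\begin{remark}
Positive eigenvalues were excluded by Ionescu--Jerison \cite{IoJe} for $V\in L^{n/2}$, and by Koch--Tataru \cite{KoTa} for a larger class that includes $L^{(n+1)/2}$. These results, like the unique continuation theorems of \cite{JeKe,KiSh}, require $V$ to be small in a critical norm on small balls. A potential in $L^{n/2,\infty}$ can violate this on a dense set of points, and strong unique continuation fails in this space \cite{Wol2}. In Theorem \ref{unique}, coercivity takes the place of smallness.
\end{remark}

As an application, consider the Cauchy problem
\begin{equation}\label{Cauchy}
i\partial_tu=Hu+F,\qquad u(0)=\psi.
\end{equation}
A pair $(a,b)$ is admissible if $a,b\ge2$ and $2/a+n/b=n/2$.

\begin{theorem}\label{Str}
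Under the equivalent conditions of Theorem \ref{zero}, the solution of \eqref{Cauchy} satisfies
\[
\norm{P_{\rm ac}(H)u}_{L^a_tL^b_x}\le C\big(\norm\psi_2+\norm F_{L^{\tilde a'}_tL^{\tilde b'}_x}\big)
\]
globally in time for all admissible $(a,b)$ and $(\tilde a,\tilde b)$. If $V\in\V(M,\delta,0)$, then $P_{\rm ac}(H)=I$, and $C$ depends only on $n,M,\delta$ and the exponents.
\end{theorem}

For potentials in $L^{n/2,\infty}$, this removes the repulsivity hypothesis from the Strichartz estimates of \cite{BPST,BoMi}. Finally, neither the range of exponents nor the class of potentials can be enlarged.

\begin{proposition}\label{sharp}\ 
\begin{itemize}
\item[\rm(1)] Let $0<\delta\le1$ and $1<p,q<\infty$. If \eqref{est} holds on $\C\setminus[0,\infty)$ for each $V\in\bigcup_M\V(M,\delta,0)$, then $(p,q)\in\RR_{\mu(\delta)}$.
\item[\rm(2)] There is $V\in L^{n/2}$ with $H\ge0$ for which \eqref{est} fails for every $(p,q)\in\RR_{1/2}$.
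\item[\rm(3)] Let $U\ge0$ be measurable, $U\notin L^{n/2,\infty}$. There is a locally bounded $V\ge0$, with $|\{V>t\}|\le|\{U>t\}|$ for all $t>0$, for which \eqref{est} fails for every $(p,q)\in\RR_{1/2}$.
\end{itemize}
\end{proposition}

Part (3) is in the spirit of the counterexample of Duyckaerts \cite{Duy2}.

\medskip
We now describe the plan of the paper. Section \ref{prelim} uses coercivity to control the singularities of $V$ below a given length scale. At that scale $V$ is then large on only a bounded number of cubes. The section also collects the free resolvent and Carleman estimates that we need.

Section \ref{exceptional} proves Theorem \ref{unique}. The main idea is a count. Suppose a nonzero solution decays faster than every exponential. Testing it with the weights $e^{k\cdot x}$ and $e^{-k\cdot x}$ for large $k$, we find two well separated cubes on which it concentrates. Blowing up at these cubes gives two new solutions of the same kind, whose potentials together have no more large cubes than $V$. Iteration yields arbitrarily many solutions, and each needs at least one large cube at every fine scale, which is a contradiction. The idea of varying a linear weight to locate concentration goes back to Wolff \cite{Wol1}. The strategy of first proving superexponential decay is that of Froese--Herbst \cite{FrHe}.

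Section \ref{Sobolev} derives the resolvent estimates by concentration-compactness \cite{Lio}, applied to the potential and the solution together. Sections \ref{Strichartz} and \ref{optimality} prove Theorem \ref{Str} and Proposition \ref{sharp}.

\section{Preliminaries}\label{prelim}

Resolvents are regarded as operators from $\H^{-1}$ to $\H^1$. A bound proved for $f\in C_0^\infty$ extends, by truncation and mollification, to all $f\in\H^{-1}$ for which its right side is finite. The class $\V(M,\delta,\kappa)$ is invariant under translations, and $V\mapsto\tau^{-2}V(\cdot/\tau)$ maps it onto $\V(M,\delta,\tau^{-2}\kappa)$. Unless stated otherwise, constants may depend on $n,M,\delta,\kappa$ and the exponents, but not otherwise on $V$.

\subsection{Elliptic estimates}

Let $V\in\V(M,\delta,\kappa)$. Put $L=\kappa+1$, $G=R(-L)$ and $G_0=R_0(-L)$. The first lemma uses Moser's test functions in a standard way; compare \cite{LSV}.

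\begin{lemma}\label{ell}
If $|s-1|<\mu(\delta)$, then $G:L^{p_s,2}\to L^{q_s,2}$ is bounded. If $p_1<t\le2$, then $G:L^{p_1,2}\to L^t$ and $G:L^{t'}\to L^{q_1,2}$ are bounded.
\end{lemma}

\begin{proof}
By duality and real interpolation, the first claim reduces to an $L^{p_s}$-$L^{q_s}$ bound for $s\ge1$. Let $f\in C_0^\infty$ be real, and put $u=Gf$ and $\theta=2q_s/q_1\ge2$. For $N>0$, the functions
\[
\varphi=u\min(|u|,N)^{\theta-2},\qquad w=u\min(|u|,N)^{\theta/2-1}
\]
lie in $\H^1$. They satisfy $u\varphi=w^2$, $|\varphi|\le|w|^{2-2/\theta}$ and $\nabla u\cdot\nabla\varphi\ge4(\theta-1)\theta^{-2}|\nabla w|^2$. Testing the equation with $\varphi$ and applying \eqref{coer} to $w$, we get
\[
\big(\delta-(1-2/\theta)^2\big)\norm{\nabla w}_2^2\le\int f\varphi\le\norm f_{p_s}\norm w_{q_1}^{2-2/\theta}.
\]
The coefficient is positive because $1-2/\theta=2(s-1)/(n-2)<\sqrt\delta$. By Sobolev's inequality, $\norm w_{q_1}^{2/\theta}\le C\norm f_{p_s}$. Letting $N\to\infty$ gives $\norm u_{q_s}\le C\norm f_{p_s}$.

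For the second claim, write $G=G_0(I-VG)$. Here $VG$ is bounded on $L^{p_1,2}$, and $G_0:L^{p_1,2}\to L^t$ is bounded. The remaining bound is the dual one.
\end{proof}

Fix
\[
s_0=1+\min\Big\{\frac1{n+1},\frac{\sqrt\delta}4\Big\},\qquad r=\frac n{1+s_0},\qquad\rho=\frac{2n+1}4.
\]
Then $s_0-1<\mu(\delta)$, $p_{s_0}\le p_*$, $1/p_1=1/r+1/q_{s_0}$ and $1<r<n/2<\rho<r_*$. For $\nu\in\Z^n$, let $Q_\nu=\nu+[0,1)^n$ and $Q_\nu^*=\nu+(-1,2)^n$, and set
\[
m_\nu=m_\nu(V)=\norm V_{L^r(Q_\nu)},\qquad a_\nu=a_\nu(u)=\norm u_{L^2(Q_\nu)},\qquad a_\nu^*=\norm u_{L^2(Q_\nu^*)}.
\]
We have $V1_{|V|\le1}\in L^\rho$ and $V1_{|V|>1}\in L^r$, with norms controlled by $M$. Since $r<\rho$, it follows that
\begin{equation}\label{m}
\norm m_{\ell^{r_*}}\le\norm m_{\ell^\rho}\le C(n,M,\delta).
\end{equation}

\begin{lemma}\label{local}
Let $|z|\le2$, and let $u\in\H^1_\loc$ solve $(-\Delta+V-z)u=f\in L^{p_*}_\loc$. Then
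\[
\norm u_{\H^1(Q_\nu)}\le C\big(a_\nu^*+\norm f_{L^{p_*}(Q_\nu^*)}\big),\qquad
\norm{Vu}_{L^{p_1}(Q_\nu)}\le Cm_\nu\big(a_\nu^*+\norm f_{L^{p_*}(Q_\nu^*)}\big).
\]
\end{lemma}

\begin{proof}
Take real $\chi,\chi_1\in C_0^\infty(Q_\nu^*)$ with $\chi_1=1$ on $Q_\nu$ and $\chi=1$ on $\supp\chi_1$. Testing with $\chi^2u$ and taking real parts gives
\[
\<H\chi u,\chi u\>=\Re z\,\norm{\chi u}_2^2+\norm{u\nabla\chi}_2^2+\Re\<\chi f,\chi u\>.
\]
By \eqref{coer} and $\H^1\subset L^{q_*}$, this bounds $\norm{\chi u}_{\H^1}$ as claimed. Next,
\[
\chi_1u=G\big(\chi_1f+(z+L)\chi_1u-[\Delta,\chi_1]u\big).
\]
The function in parentheses is controlled in $L^{p_{s_0}}$, so Lemma \ref{ell} controls $u$ in $L^{q_{s_0}}(Q_\nu)$. H\"older's inequality gives the second bound.
\end{proof}

\begin{lemma}\label{compact}
Let $V_j\in\V(M,\delta,\kappa_j)$, $\kappa_j\to\kappa$, $|z_j|\le2$ and $z_j\to z$. Suppose that $u_j\in\H^1_\loc$ is bounded in $L^2_\loc$ and that $(-\Delta+V_j-z_j)u_j\to f$ in $L^{p_*}_\loc$. Then, along a subsequence, $V_j\rightharpoonup V\in\V(M,\delta,\kappa)$ weakly in $L^r_\loc$, $u_j\to u\in\H^1_\loc$ in $L^2_\loc$, and $V_ju_j\to Vu$ as distributions. In particular, $(-\Delta+V-z)u=f$.
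\end{lemma}

\begin{proof}
Choose $t$ with $\max\{r,p_1\}<t<n/2$. A subsequence of $V_j$ converges weakly in $L^t_\loc$, and both conditions defining $\V$ pass to the limit. By Lemma \ref{local}, $u_j$ is bounded in $\H^1_\loc$. As $t'<q_1$, a further subsequence converges strongly in $L^2_\loc\cap L^{t'}_\loc$.
\end{proof}

\begin{lemma}\label{neg}
The negative spectrum of $H$ consists of eigenvalues of finite multiplicity, which can accumulate only at $0$. The corresponding eigenfunctions lie in $L^{q_1,2}$ and in $L^t$ for $p_1\le t\le q_1$.
\end{lemma}

\begin{proof}
We have $V\in L^r+L^{r_*}$. Functions in this space act boundedly from $\H^1$ to $\H^{-2}$, and $C_0^\infty$ is dense in it. Hence $V:\H^1\to\H^{-2}$ is compact, so $G-G_0=-G_0VG$ is compact on $L^2$, and Weyl's theorem applies. An eigenfunction $\psi$ with eigenvalue $\lambda<0$ lies in $\H^1\subset L^{q_{3/4},2}\cap L^{q_1,2}$. Therefore $\psi=-R_0(\lambda)V\psi$ also lies in $L^{p_{3/4},2}$, and $p_{3/4}<p_1$.
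\end{proof}

\subsection{The free resolvent and Carleman estimates}

Define the mutually dual spaces $X$ and $X^*$ by
\[
\norm f_X=\big\|\norm f_{L^{p_1}(Q_\nu)}\big\|_{\ell^{p_*}},\qquad
\norm u_{X^*}=\big\|\norm u_{L^{q_1}(Q_\nu)}\big\|_{\ell^{q_*}}.
\]
Test functions are dense in both. With $\alpha=1/(n+1)$,
\begin{equation}\label{emb}
\H^1\subset\W^{\alpha,q_*}\subset X^*\subset L^{q_*},\qquad L^{p_*}\subset X\subset\W^{-\alpha,p_*}\subset\H^{-1}.
\end{equation}
To see that $\W^{\alpha,q_*}\subset X^*$, note that the kernel of $(1-\Delta)^{-\alpha/2}$ is $O(|x|^{\alpha-n}e^{-|x|/2})$ and that $1/q_*-1/q_1=\alpha/n$. This operator thus maps $L^{q_*}(Q_{\nu'})$ to $L^{q_1}(Q_\nu)$ with norm $O(e^{-|\nu-\nu'|/2})$, and one sums by Young's inequality. The other inclusions follow from Sobolev's and H\"older's inequalities and duality.

Suppose that $u\in\H^1_\loc$ solves $(-\Delta+V-z)u=0$ with $|z|\le2$. Let $S\subset\Z^n$, $U=\bigcup_{\nu\in S}Q_\nu$ and $U^*=\bigcup_{\nu\in S}Q_\nu^*$, and let $|\nabla\phi|\le A$ on $U^*$. Lemma \ref{local} and H\"older's inequality for sequences give
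\begin{equation}\label{key}
\norm{1_Ue^\phi Vu}_X\le C_A\norm m_{\ell^{r_*}(S)}\norm{e^\phi u}_{L^{q_*}(U^*)}.
\end{equation}
By \eqref{m}, the factor $\norm m_{\ell^{r_*}(S)}$ is small when $S$ is far from the origin, even though $V$ need not be small there in $L^{n/2,\infty}$.

We quote three estimates. Let $B^*$ be the space with norm $\sup_{R\ge1}R^{-1/2}\norm u_{L^2(|x|<R)}$, and let $Y=\W^{\alpha,q_*}\cap(1-\Delta)^{-1/2}B^*$. Then $Y\subset X^*\cap B^*\cap\H^1_\loc$.

\begin{proposition}\label{quoted}\ 
\begin{itemize}
\item[\rm(1)] {\rm\cite[Theorem 1.1]{IoSc}} $R_0(z):X\to Y$ is bounded uniformly for $1/2\le\Re z\le2$, $0<|\Im z|\le1$.
\item[\rm(2)] {\rm\cite[Theorem 1.2]{IoSc}} Let $N\ge0$, $0<\gamma\le1$ and $w=(1+|x|^2)^N(1+\gamma|x|^2)^{-N}$. If $u\in Y$ and $R^{-1}\int_{R<|x|<2R}|u|^2\to0$ as $R\to\infty$, then
\[
\norm{wu}_{q_*}\le C_N\norm{w(\Delta+1)u}_X,
\]
with $C_N$ independent of $\gamma$.
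\item[\rm(3)] {\rm\cite[Proposition 4]{KoTa}} Let $\phi(x)=h(\log|x|)$, where
\[
h'(t)=\frac14+\Big(\tau e^{t/2}-\frac14\Big)\frac{\tau^2}{\tau^2+\ep e^t}.
\]
If $v\in\H^1_\loc$ is supported in $|x|>1$ and $|x|^{-1/4}v\in L^2$, then
\[
\norm{e^\phi v}_{q_*}\le C\norm{e^\phi(\Delta+1)v}_X,
\]
with $C$ uniform for all large $\tau$ and all small $\ep>0$.
\end{itemize}
\end{proposition}

The cited statements are stronger. In (1) and (2) they have on the right a norm dominated by that of $\W^{-\alpha,p_*}$. In (3), where we took the long-range potential to be $1$ and $\tau_1=1/4$, the two sides are $\ell^2$ sums over dyadic shells of $\W^{\alpha,q_*}$ and $\W^{-\alpha,p_*}$ norms. The forms above follow from \eqref{emb} and $p_*\le2\le q_*$.

Write $R_0^+(z)$ for $R_0(z)$ if $\Im z>0$, and for $R_0(z+i0)$ if $z>0$. By (1) and density, $R_0^+(1):X\to Y$ is bounded. We record two standard consequences. First,
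\begin{equation}\label{flux}
\lim_{R\to\infty}\frac1R\int_{R<|x|<2R}|R_0^+(1)g|^2\,dx=\Im\<R_0^+(1)g,g\>,\qquad g\in X.
\end{equation}
For $g\in C_0^\infty$ this follows from Green's formula and the outgoing asymptotics of $R_0^+(1)g$. It extends to $X$ because $Y\subset X^*\cap B^*$.

Second, let $z_j\to z$ with $z_j$ as in (1) and $\Im z_j>0$. If $g_j$ is bounded in $X$ and $g_j\to g$ as distributions, then
\begin{equation}\label{limit}
R_0(z_j)g_j\to R_0^+(z)g\quad\text{as distributions}.
\end{equation}
Indeed, $g_j\rightharpoonup g$ weakly in $X$. For $\varphi\in C_0^\infty$, the functions $R_0(\bar z_j)\varphi$ converge pointwise and are dominated by $C(1+|x|)^{-(n-1)/2}\in X^*$, so they converge strongly in $X^*$.

The last estimate is a variant of the Carleman inequality of \cite{KRS}. Its proof uses an embedding of the type found in \cite{Hab}.

\begin{lemma}\label{linear}
Let $A^{-1}\le|k|\le A$ and $0\le\lambda\le1$. If $e^{k\cdot x}v\in\H^1$, then
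\[
\norm{e^{k\cdot x}v}_{q_*}\le C_A\norm{e^{k\cdot x}(\Delta+\lambda)v}_X.
\]
\end{lemma}

\begin{proof}
Put $P(\xi)=|\xi|^2-|k|^2-\lambda+2ik\cdot\xi$ and $N(h)=\norm{|P|^{1/2}\hat h}_2$. We claim that
\begin{equation}\label{Xhalf}
\norm h_{\W^{\alpha,q_*}}\le C_AN(h),\qquad h\in\H^1.
\end{equation}
After a rotation, $k=|k|e_1$. Fix a small $c=c(A)>0$. Where $|P|\ge c$ we have $|P|\ge c'(1+|\xi|^2)$, and this part of $h$ is handled by \eqref{emb}.

For $t\le c$, the set $\{|P|\le t\}$ is contained in
\[
\big\{|\xi_1|\le Ct,\ \big||\xi'|-(|k|^2+\lambda)^{1/2}\big|\le Ct\big\}.
\]
Suppose $\hat h$ is supported there. The Stein--Tomas theorem in $\R^{n-1}$, whose exponent is $q_1$, and Bernstein's inequality in $x_1$ give $\norm h_{q_1}\le Ct^{1/2+1/n}\norm h_2$. Interpolation with $L^2$ gives $\norm h_{q_*}\le Ct^{1/2+\alpha/2}\norm h_2$. Summing over the dyadic regions $|P|\sim t$ proves \eqref{Xhalf}.

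Now take $h=e^{k\cdot x}v$, so that $P(D)h=-e^{k\cdot x}(\Delta+\lambda)v$, and define $h_1$ by $\hat h_1=\hat hP/|P|$. Then $N(h_1)=N(h)$, and
\[
N(h)^2=\<P(D)h,h_1\>\le\norm{P(D)h}_X\norm{h_1}_{X^*}\le C_A\norm{P(D)h}_XN(h).
\]
Another application of \eqref{Xhalf} finishes the proof.
\end{proof}

\begin{corollary}\label{Mobius}
Let $T$ be a M\"obius transformation with no pole in a closed ball $D$, let $g\in\R^n\setminus\{0\}$, and let $\phi=g\cdot T+\mathrm{const}$. Put $\phi_R=R\phi(\cdot/R)$. If $v\in\H^1$ is supported in the interior of $RD$, then
\[
\norm{e^{\phi_R}v}_{q_*}\le C\norm{e^{\phi_R}\Delta v}_X,
\]
with $C$ independent of $R\ge1$.
\end{corollary}

\begin{proof}
The M\"obius map $T_R=RT(\cdot/R)$ is bi-Lipschitz on $RD$, uniformly in $R$. Composition with it therefore changes the norms of $L^{q_*}$ and $X$ by bounded factors. Let $J=|\det T_R'|^{1/n}$ and write $v=J^{(n-2)/2}\,\tilde v\circ T_R$. Conformal covariance gives $\Delta v=J^{(n+2)/2}(\Delta\tilde v)\circ T_R$. Now apply Lemma \ref{linear} to $\tilde v$ with $k=g$ and $\lambda=0$.
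\end{proof}

\section{The exceptional set}\label{exceptional}

We say that $u$ is {\it rapidly decaying} if $e^{A|x|}u\in L^2$ for every $A$. All solutions in this section belong to $\H^1_\loc$.

\subsection{Rapidly decaying solutions}

The first lemma shows that, at zero energy, a bound in an open set of exponential weights improves itself to rapid decay.

\begin{lemma}\label{open}
Let $V\in\V(M,\delta,0)$ and $-\Delta u+Vu=0$. If the convex set
\[
\Omega=\Big\{k\in\R^n:\sup_\nu e^{k\cdot\nu}a_\nu<\infty\Big\}
\]
has an interior point, then $u$ is rapidly decaying.
\end{lemma}

\begin{proof}
It suffices to show that $\Omega=\R^n$. Suppose not. Then $\partial\Omega$ contains a nonzero point. Choose an interior point $k$ so close to it that $\beta=\dist(k,\partial\Omega)<|k|$, and put $\phi_0(x)=k\cdot x+\beta|x|$. We have
\begin{equation}\label{limsup}
\limsup_{|\nu|\to\infty}|\nu|^{-1}\log\big(e^{\phi_0(\nu)}a_\nu\big)=0.
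\end{equation}
Indeed, each ball $B(k,\beta')$ with $\beta'<\beta$ lies in the convex hull of finitely many points of $\Omega$, which shows that the upper limit is at most $0$. If it were negative, $\Omega$ would contain a ball about $k$ of radius larger than $\beta$.

Choose $\nu_j$ realizing \eqref{limsup}, with $R_j=|\nu_j|\to\infty$ and $\nu_j/R_j\to\omega$. Then $g=\nabla\phi_0(\omega)=k+\beta\omega$ is nonzero.

We construct a weight that touches $\phi_0$ from below at $\omega$. For $t>0$, let $\zeta=t(g-2(g\cdot\omega)\omega)$, and define the M\"obius map
\[
T(\omega+y)=\frac{y-|y|^2\zeta}{1-2\zeta\cdot y+|\zeta|^2|y|^2}=y+2(\zeta\cdot y)y-|y|^2\zeta+O(|y|^3).
\]
With $\phi=\phi_0(\omega)+g\cdot T$, we get
\[
(\phi_0-\phi)(\omega+y)=\frac\beta2\big(|y|^2-(y\cdot\omega)^2\big)+\big[(\zeta\cdot g)|y|^2-2(\zeta\cdot y)(g\cdot y)\big]+O(|y|^3).
\]
The bracket is $t$ times a fixed quadratic form, whose value at $y=\omega$ is $|g|^2>0$. So the whole quadratic part is positive definite for small $t$. Fix such a $t$. There are then $c>0$ and $0<d<1/10$ such that $T$ has no pole in $\overline{B(\omega,4d)}$ and
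\[
\phi\le\phi_0-c\quad\text{for }d/2\le|x-\omega|\le4d.
\]

Take $\chi\in C_0^\infty(B(\omega,2d))$ equal to $1$ on $B(\omega,d)$. For $R=R_j$, put $\chi_R=\chi(\cdot/R)$ and $v=\chi_Ru$. Corollary \ref{Mobius} and \eqref{key} give, for large $j$,
\[
\norm{e^{\phi_R}v}_{q_*}\le C\norm m_{\ell^{r_*}(|\nu|\ge R/2)}\norm{e^{\phi_R}u}_{L^{q_*}(B(R\omega,3dR))}+C\norm{e^{\phi_R}[\Delta,\chi_R]u}_X.
\]
The coefficient of the first term tends to $0$, so the contribution of $B(R\omega,dR)$ is absorbed by the left side. What remains involves only the $O(R^n)$ cubes meeting the annulus $dR\le|x-R\omega|\le3dR$. On them $\phi_R\le\phi_0-cR$, because $\phi_0$ is homogeneous. By Lemma \ref{local} and \eqref{limsup},
\[
\norm{e^{\phi_R}v}_{q_*}\le e^{-cR+o(R)}.
\]
On the other hand, $\phi_R(\nu_j)=\phi_0(\nu_j)+o(R)$, so the cube $Q_{\nu_j}$ alone contributes at least $e^{-o(R)}$ to the left side. This is a contradiction.
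\end{proof}

The second lemma finds the two cubes at which we shall blow up.

\begin{lemma}\label{peaks}
There are $\eta,\ep,C>0$, depending only on $n,M,\delta$, with the following property. Let $V\in\V(M,\delta,1)$ and $0\le\lambda\le1$, and let $u\ne0$ be a rapidly decaying solution of $(-\Delta+V)u=\lambda u$. Then $\sup_\nu m_\nu>\eta$. Moreover, there are $k\in\R^n$ with $1\le|k|\le2$ and $\nu^\pm\in\Z^n$ with $a_{\nu^\pm}>0$ such that
\begin{equation}\label{peak}
a_\nu\le Ca_{\nu^\pm}\exp\big(\mp k\cdot(\nu-\nu^\pm)-\ep|\nu-\nu^\pm|\big),\qquad\nu\in\Z^n.
\end{equation}
\end{lemma}

\begin{proof}
Let $S=\{\nu:m_\nu>\eta\}$. By \eqref{m}, we have $\#S\le C\eta^{-\rho}$ and $\norm m_{\ell^{r_*}(\Z^n\setminus S)}\le C\eta^{1-\rho/r_*}$. Let $1\le|k|\le2$. By Lemma \ref{local}, $e^{k\cdot x}u\in\H^1$. We apply Lemma \ref{linear}, and estimate $Vu$ by \eqref{key} off $S$ and by Lemma \ref{local} on $S$:
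\[
\norm{e^{k\cdot x}u}_{q_*}\le C\eta^{1-\rho/r_*}\norm{e^{k\cdot x}u}_{q_*}+C\sum_{\nu\in S}e^{k\cdot\nu}a_\nu^*.
\]
Fix $\eta$ so that the first term can be absorbed. Let $S^*$ be the set of $\nu$ such that $a_\nu>0$ and $Q_\nu$ meets $Q^*_{\nu'}$ for some $\nu'\in S$. Since $u\ne0$, both $S$ and $S^*$ are nonempty. Also $\#S^*\le C$, and
\begin{equation}\label{max}
\sup_{\nu\in\Z^n}e^{k\cdot\nu}a_\nu\le C\max_{\nu\in S^*}e^{k\cdot\nu}a_\nu,\qquad1\le|k|\le2.
\end{equation}

Consider the hyperplanes $\{k:k\cdot(\nu-\nu')=\pm\log(a_{\nu'}/a_\nu)\}$ for distinct $\nu,\nu'\in S^*$. Their number is bounded. By comparing volumes, we find a closed ball $\overline{B(k,\ep)}\subset\{1\le|k'|\le2\}$ that misses all of them, with $\ep=\ep(n,M,\delta)$. For each sign, the maximum of $e^{\pm k'\cdot\nu}a_\nu$ over $S^*$ is then attained at the same point $\nu^\pm$ for all $k'$ in this ball. Given $\nu\ne\nu^\pm$, apply \eqref{max} at $\pm k'$, where $k'=k\pm\ep(\nu-\nu^\pm)/|\nu-\nu^\pm|$. This gives \eqref{peak}.
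\end{proof}

\begin{proof}[Proof of Theorem \ref{unique} (1)]
Fix $M$ and $\delta$. Call $V$ {\it bad} if it lies in $\V(M,\delta,\kappa)$ for some $\kappa$, and $(-\Delta+V)u=\lambda u$ has a nonzero rapidly decaying solution for some $\lambda\ge0$. For $j\ge0$, put
\[
V_{(j)}(x)=4^{-j}V(2^{-j}x),\qquad b_j(V)=\sum_\nu m_\nu(V_{(j)})^{r_*}.
\]
By \eqref{m}, $b_j(V)\le\Lambda=\Lambda(n,M,\delta)$ for all $j$.

Let $V$ be bad. The function $u_j=u(2^{-j}\cdot)$ solves the equation with potential $V_{(j)}\in\V(M,\delta,4^{-j}\kappa)$ and energy $4^{-j}\lambda$. So Lemma \ref{peaks} applies to it for large $j$. In particular,
\begin{equation}\label{lower}
b_j(V)\ge\eta^{r_*}\quad\text{for all large }j.
\end{equation}

{\it Step 1: separation.} Let $k_j$ and $\nu_j^\pm$ be given by Lemma \ref{peaks} for $u_j$. We claim that $|\nu_j^+-\nu_j^-|\to\infty$. If not, multiply the two inequalities \eqref{peak} and sum over $\nu$. Along a subsequence we obtain $\norm{u_j}_2^2\le C'\sup_\nu a_\nu(u_j)^2$, with $C'$ independent of $j$. This says that a fixed fraction of $\int|u|^2$ lies in a single cube of side $2^{-j}$, which is impossible for large $j$.

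{\it Step 2: splitting.} Put
\[
V_j^\pm=V_{(j)}(\cdot+\nu_j^\pm),\qquad u_j^\pm=u_j(\cdot+\nu_j^\pm)/a_{\nu_j^\pm}(u_j).
\]
By \eqref{peak}, $u_j^\pm$ is bounded in $L^2_\loc$. By Lemma \ref{compact}, any sequence of $j$'s has a subsequence along which $k_j\to k$, $V_j^\pm\rightharpoonup V^\pm\in\V(M,\delta,0)$ and $u_j^\pm\to u^\pm$. The limits satisfy
\[
-\Delta u^\pm+V^\pm u^\pm=0,\qquad a_0(u^\pm)=1,\qquad a_\nu(u^\pm)\le Ce^{\mp k\cdot\nu-\ep|\nu|}.
\]
By Lemma \ref{open}, $u^\pm$ are rapidly decaying. Hence $V^+$ and $V^-$ are both bad.

Fix $i\ge0$ and $N$. We have $(V_j^\pm)_{(i)}=V_{(i+j)}(\cdot+2^i\nu_j^\pm)$. By Step 1, the two index sets $\{\nu+2^i\nu_j^\pm:|\nu|\le N\}$ are disjoint for large $j$. Using the weak lower semicontinuity of each $m_\nu$ and then letting $N\to\infty$, we get
\begin{equation}\label{split}
b_i(V^+)+b_i(V^-)\le\liminf_jb_{i+j}(V),
\end{equation}
where $j$ runs through the subsequence.

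{\it Step 3: counting.} Suppose that $V_1,\dots,V_K$ are bad, with repetitions allowed, and that $\sum_lb_i(V_l)\le\Lambda$ for all $i\ge0$. Apply Step 2 to all of them along a common subsequence. By \eqref{split}, we obtain $2K$ bad potentials with the same property. If one bad potential exists, there are therefore such families with $K$ arbitrarily large. But \eqref{lower}, with $j$ large for every member of the family, gives $K\eta^{r_*}\le\Lambda$. So no potential is bad.
\end{proof}

\subsection{Positive eigenvalues and resonances}

\begin{proposition}\label{outgoing}
Let $V\in\V(M,\delta,\kappa)$, and let $u\in\H^1_\loc\cap L^{q_*}$ solve $(-\Delta+V)u=u$. Then $Vu\in X$. If moreover $u=-R_0^+(1)Vu$, then $u=0$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{key} with $\phi=0$. For the second, note that $u\in Y$ and that $\<u,Vu\>$ is real. By \eqref{flux}, Proposition \ref{quoted} (2) applies to $u$. Its weight $w$ is bounded, and $|\nabla\log w|\le2N$. Using \eqref{key} outside a large ball depending on $N$, we get
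\[
\norm{wu}_{q_*}\le C_N\norm{wVu}_X\le\tfrac12\norm{wu}_{q_*}+C(N,u,V).
\]
Letting $\gamma\to0$ shows that $|x|^{2N}u\in L^{q_*}$ for every $N$.

Next fix $A\ge1$. For large $R$, take a cutoff $\chi_R$ that vanishes for $|x|\le R$, equals $1$ for $|x|\ge R+1$, and has derivatives bounded uniformly in $R$. We apply Proposition \ref{quoted} (3) to $v=\chi_Ru$ with $\tau=A\sqrt R$. All weighted norms are finite, because $e^\phi\le C_{\tau,\ep}|x|^{1/4}$ for $|x|\ge1$. Since $0\le h'(t)\le\tau e^{t/2}$ for $t\ge0$, we have $|\nabla\phi|\le2A$ for $|x|\ge R/4$.

For $R\ge R(A,V)$, \eqref{key} therefore lets us absorb the term $\chi_RVu$, up to a contribution from the cubes near $|x|=R$. That contribution and the commutator $[\Delta,\chi_R]u$ are estimated by Lemma \ref{local}. We obtain
\[
\norm{e^\phi\chi_Ru}_{q_*}\le C_AR^ne^{h(\log2R)}\norm u_{q_*}.
\]
As $\ep\to0$, we have $h(\log4R)-h(\log2R)\to2(2-\sqrt2)AR\ge AR$. Hence
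\[
\norm u_{L^{q_*}(|x|>4R)}\le C_AR^ne^{-AR}\norm u_{q_*}\quad\text{for all large }R.
\]
Since $A$ is arbitrary, $u$ is rapidly decaying. By Theorem \ref{unique} (1), $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique} (2)]
By scaling and complex conjugation, we may take $\lambda=1$ and the upper sign. Let $u\in L^{q_1,2}$ satisfy $u=-R_0^+(1)Vu$. Then $(\Delta+1)u=Vu\in L^{p_1,2}\subset\H^{-1}$, so $u\in\H^1_\loc$. Proposition \ref{free} gives $u\in L^{q,2}$ for $q$ slightly smaller than $q_*$, and hence $u\in L^{q_*}$. Proposition \ref{outgoing} shows that $u=0$.

If $u\in\H^1$ is an eigenfunction with eigenvalue $1$, then $Vu\in X$ and
\[
u=-R_0(1+i\ep)Vu-i\ep R_0(1+i\ep)u.
\]
The last term tends to $0$ in $L^2$ as $\ep\searrow0$. By \eqref{limit}, $u=-R_0^+(1)Vu$, so again $u=0$.
\end{proof}

\section{Uniform Sobolev estimates}\label{Sobolev}

We first prove the estimate at unit energy for the Stein--Tomas pair.

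\begin{proposition}\label{unit}
There is $C=C(n,M,\delta,\kappa)$ such that $\norm{R(z)f}_{q_*}\le C\norm f_{p_*}$ whenever $V\in\V(M,\delta,\kappa)$, $|z|=1$, $\Re z\ge1/2$ and $z\ne1$.
\end{proposition}

\begin{proof}
By conjugation we may assume $\Im z>0$. If the claim fails, there are $V_j\in\V(M,\delta,\kappa)$, $z_j\to z$, $f_j\in C_0^\infty$ and $u_j\in\H^1$ such that
\[
u_j=R_0(z_j)(f_j-V_ju_j),\qquad\norm{u_j}_{q_*}=1,\qquad\norm{f_j}_{p_*}\to0.
\]
Define $t$ by $1/t=1/p_*-1/\rho$. Then $q_*<t<\infty$, because $p_*<\rho<r_*$. Lemma \ref{local}, \eqref{m} and $\norm{a(u_j)}_{\ell^{q_*}}\le1$ give
\[
\norm{V_ju_j}_X\le C\norm{a(u_j)}_{\ell^t}+C\norm{f_j}_{p_*}\le C\sup_\nu a_\nu(u_j)^{1-q_*/t}+o(1).
\]
In particular, $V_ju_j$ is bounded in $X$. By Proposition \ref{quoted} (1), $\norm{V_ju_j}_X$ is also bounded below for large $j$. After translating $V_j$, $u_j$ and $f_j$, we may thus assume that $a_0(u_j)\ge c>0$.

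Lemma \ref{compact} now gives limits $V\in\V(M,\delta,\kappa)$ and $0\ne u\in\H^1_\loc\cap L^{q_*}$ with $(-\Delta+V-z)u=0$. By \eqref{limit}, $u=-R_0^+(z)Vu$. If $z=1$, this contradicts Proposition \ref{outgoing}. If $\Im z>0$, then $u\in\H^1$ because $Vu\in X\subset\H^{-1}$, so a self-adjoint operator has a nonreal eigenvalue. This is also impossible.
\end{proof}

To reach the other exponents, note that $(p_s,q_{s'})\in\RR_\mu$ if and only if
\[
0\le s-s'\le\frac2{n+1},\qquad1-\mu<s<\frac32,\qquad\frac12<s'<1+\mu.
\]
The power of $|z|$ in \eqref{est} is then $(s'-s)/2$. We write $\norm\cdot_{s,s'}$ for the operator norm from $L^{p_s,2}$ to $L^{q_{s'},2}$.

\begin{lemma}\label{boot}
Let $V\in\V(M,\delta,\kappa)$, $|z|=1$, $z\ne1$ and $z\notin\sigma(H)$. Suppose that $\norm{R(z)}_{L^t\to L^{t'}}\le K$ for $t=p_*$ or $t=2$. If $(p_s,q_{s'})\in\RR_{1/2}$ and $s'\ge1$, then
\[
\norm{R(z)}_{s,s'}\le C_K\big(1+\norm G_{s,s'}\big).
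\]
\end{lemma}

\begin{proof}
Write $R=R(z)$ and $R_0=R_0(z)$. The identity
\[
R=G+(z+L)G^2+(z+L)^2GRG
\]
and Lemma \ref{ell} give $\norm R_{1,1}\le C_K$. Iterating $R=R_0-RVR_0$, we have
\[
R=\sum_{j=0}^{n-1}R_0(-VR_0)^j+R(-VR_0)^n.
\]
By Proposition \ref{free}, $VR_0$ maps $L^{p_{s_1},2}$ to $L^{p_{s_2},2}$ whenever $1\le s_2\le s_1\le s$ and $s_1-s_2\le2/(n+1)$. Hence the sum is bounded from $L^{p_s,2}$ to $L^{q_{s'},2}$. Since $(s-1)/n\le2/(n+1)$, we also see that $g=(-VR_0)^nf$ is bounded in $L^{p_s,2}\cap L^{p_1,2}$ by $C\norm f_{L^{p_s,2}}$. Thus $Rg$ is bounded in $L^{q_1,2}$. Finally,
\[
Rg=Gg+(z+L)(G_0-GVG_0)Rg.
\]
The operator $G_0$ maps $L^{q_1,2}$ into $L^{q_s,2}\cap L^{q_{s'},2}$, so each term is bounded in $L^{q_{s'},2}$ as claimed.
\end{proof}

\begin{lemma}\label{median}
Let $(p_s,q_{s'})\in\RR_\mu$, and let $s''$ be the point of $[s',s]$ closest to $1$. Then $|s''-1|<\mu$. For $z\notin\sigma(H)\cup[0,\infty)$,
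\[
\norm{R(z)}_{s,s'}\le C|z|^{(s'-s)/2}\big(1+\norm{R(z)}_{s'',s''}\big),
\]
with $C$ depending only on $n,M,s,s'$.
\end{lemma}

\begin{proof}
The first claim follows from $s>1-\mu$ and $s'<1+\mu$. Both $(p_s,q_{s''})$ and $(p_{s''},q_{s'})$ lie in $\RR_{1/2}$. Apply Proposition \ref{free} to the identity $R=R_0-R_0(V-VRV)R_0$, in which the middle factor maps $L^{q_{s''},2}$ to $L^{p_{s''},2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $0\in\Sigma$, we have $|z|\ge\ep\kappa$. The estimate \eqref{est} and the condition on $z$ are scale invariant, so we may assume $|z|=1$ and $\kappa\le1/\ep$. Then $V\in\V(M,\delta,1/\ep)$, and we use the preceding results for this class.

If $\Re z\ge1/2$, Proposition \ref{unit} gives the hypothesis of Lemma \ref{boot} with $t=p_*$. If $\Re z<1/2$, then $\dist(z,[0,\infty))\ge1/2$. Since $\Sigma\subset[-\kappa,0]$, we also have
\[
\dist(z,\Sigma)\ge\max\{\ep\kappa,1-\kappa\}\ge\ep/(1+\ep).
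\]
So the hypothesis holds with $t=2$. In both cases Lemmas \ref{boot} and \ref{ell} bound $\norm{R(z)}_{s,s}$ for $1\le s<1+\mu(\delta)$. Duality covers $1-\mu(\delta)<s<1$, and Lemma \ref{median} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Take $\lambda=1$, $f\in C_0^\infty$ and $\ep_j\searrow0$. By Theorem \ref{main}, $u_j=R(1+i\ep_j)f$ is bounded in $L^{q_*}$, and by Lemma \ref{local}, $Vu_j$ is bounded in $X$. By Lemma \ref{compact} and \eqref{limit}, every weak limit point $u$ lies in $\H^1_\loc\cap L^{q_*}$ and solves $u=R_0^+(1)(f-Vu)$. This solution is unique by Proposition \ref{outgoing}. So the limit exists for $f\in C_0^\infty$, and the uniform bound extends it to $L^{p,2}$. Absolute continuity follows from Stone's formula, since $\<R(z)f,f\>$ is locally bounded up to $(0,\infty)$.

(2) Write $(p,q)=(p_s,q_{s'})$, and suppose that \eqref{est} holds on $(-\infty,0)$. If $s'<1<s$, Theorem \ref{main} applies directly. If $s'\ge1$, rescale so that $|z|=1$. Then $G=R(-1)$, and the assumption bounds $\norm G_{s,s'}$ uniformly over all rescalings of $V$. The hypothesis of Lemma \ref{boot} was verified in the preceding proof, so \eqref{est} follows. The case $s\le1$ is dual.
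\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
If $V$ is subcritical, Theorem \ref{main} gives \eqref{KRS} for $z\notin[0,\infty)$. The remaining $z$ follow by continuity.

Conversely, assume \eqref{KRS}. For $t>0$, the operators
\[
A_t=(t-\Delta)^{-1/2}:L^{p_1,2}\to L^2,\qquad B_t=V(t-\Delta)^{-1/2}:L^2\to L^{p_1,2}
\]
are bounded uniformly in $t$. Inequality \eqref{KRS} extends to Schwartz functions. Applying it to $u=R_0(-t)g$ with $z=-t$, we get
\[
\norm g_{L^{p_1,2}}\le\norm{(I+B_tA_t)g}_{L^{p_1,2}}+\norm{Vu}_{L^{p_1,2}}\le C\norm{(I+B_tA_t)g}_{L^{p_1,2}}.
\]
By density this holds for all $g\in L^{p_1,2}$. Let $K_t=A_tB_t$, which is self-adjoint on $L^2$. Taking $g=B_th$ gives
\[
\norm h_2\le\norm{(I+K_t)h}_2+C\norm{B_th}_{L^{p_1,2}}\le C_1\norm{(I+K_t)h}_2,
\]
with $C_1$ independent of $t$. Hence $-\Delta+V+t:\H^1\to\H^{-1}$ is an isomorphism for every $t>0$.

It follows that the restriction of $-\Delta+V$ to $\{u\in\H^1:(-\Delta+V)u\in L^2\}$ is self-adjoint, has no negative spectrum, and has domain dense in $\H^1$. The form of $-\Delta+V$ is therefore nonnegative on $\H^1$. This means $I+K_t\ge0$, and so $I+K_t\ge1/C_1$. Letting $t\to0$ gives $-\Delta+V\ge-C_1^{-1}\Delta$.
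\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Assume (b), and let $R_1(z)$ be the resolvent of $H+W$. Theorem \ref{main} applies to it with $\kappa=0$. We claim that
\[
\norm u_{L^{q_1,2}}\le C\norm{(H-z)u}_{L^{p_1,2}}
\]
for all $u\in\H^1$ and all small $z\notin[0,\infty)$. If not, there are $z_j\to0$ and $u_j\in\H^1$ with $\norm{u_j}_{L^{q_1,2}}=1$ and $f_j=(H-z_j)u_j\to0$ in $L^{p_1,2}$. Since $u_j=R_1(z_j)(f_j+Wu_j)$, the norm $\norm{u_j}_{L^2(\supp W)}$ is bounded below for large $j$. The equation bounds $u_j$ in $\H^1_\loc$. So a subsequence converges in $L^2_\loc$ to a nonzero $u\in L^{q_1,2}$ with $\Delta u=Vu\in L^{p_1,2}\subset\dot\H^{-1}$. Then $u\in\dot\H^1$, contrary to (b).

The claim and Lemma \ref{neg} give (a), and they show that there are finitely many negative eigenvalues. The identity
\[
R=R_1+R_1(W+WRW)R_1
\]
then bounds $\norm{R(z)}_{s,s}$ near $z=0$ for $|s-1|<\mu(\delta_0)$, because $W$ is bounded and compactly supported. Lemma \ref{median} gives \eqref{est} near $0$ for all $(p,q)\in\RR_{\mu(\delta_0)}$. Away from $0$ we apply Theorem \ref{main} to $V\in\V(M,\delta_0,\norm W_\infty)$.

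Now assume (a). By Lemma \ref{neg}, the negative spectral subspace has a finite orthonormal basis of eigenfunctions $\psi_l\in L^{p_1}\cap L^{q_1,2}$. Let $P=1_{[0,\infty)}(H)$. Then $R(-t)P:L^{p_1,2}\to L^{q_1,2}$ is bounded uniformly for small $t>0$. For $u\in P\H^1$,
\[
|\<u,f\>|^2\le\<(H+t)u,u\>\<R(-t)Pf,f\>.
\]
Letting $t\to0$ gives $\norm u_{L^{q_1,2}}^2\le C\<Hu,u\>$, and therefore $\norm{\nabla u}_2^2\le C\<Hu,u\>$. For general $u\in\H^1$ this implies
\[
\<Hu,u\>\ge c\norm{\nabla u}_2^2-C\sum_l|\<u,\psi_l\>|^2.
\]
Since $|\<u,\psi_l\>|\le\norm u_{L^2(|x|<R)}+C\norm{\psi_l}_{L^{p_1}(|x|>R)}\norm{\nabla u}_2$, the second condition in (b) holds with $W=C1_{|x|<R}$ and $R$ large.

Finally, let $f\in C_0^\infty$. As $t\searrow0$, $R(-t)f$ is bounded in $L^{q_1,2}$, and hence in $\dot\H^1$ by the equation. A weak limit $v\in\dot\H^1$ solves $-\Delta v+Vv=f$. Any $u\in\dot\H^1$ with $-\Delta u+Vu=0$ thus satisfies $\<f,u\>=0$ for all $f$, so $u=0$.
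\end{proof}

\section{Strichartz estimates}\label{Strichartz}

We follow the scheme of Rodnianski--Schlag \cite{RoSc}, which is based on Kato's smooth perturbation theory; see also \cite{BoMi,Miz}. The free input is \cite[Theorem 10.1]{KeTa}. It gives all admissible estimates for $-\Delta$, with the endpoint spaces improved to $L^2_tL^{q_1,2}_x$ and $L^2_tL^{p_1,2}_x$.

\begin{proof}[Proof of Theorem \ref{Str}]
Let $P=P_{\rm ac}(H)$. By Corollary \ref{cor} and Theorem \ref{zero}, $I-P$ is the projection onto the finitely many negative eigenfunctions. By Lemma \ref{neg}, $P$ is bounded on $L^{q_1,2}$ and on $L^{\tilde b'}$.

Theorem \ref{zero} bounds $\norm{PR(z)}_{1,1}$ outside small discs about the negative eigenvalues. The maximum principle bounds it inside these discs, where $PR(z)$ is holomorphic. With $w=|V|^{1/2}\in L^{n,\infty}$, we conclude that
\[
\sup_{\Im z>0}\norm{wPR(z)w}_{L^2\to L^2}<\infty.
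\]

It suffices to consider $t\ge0$ and test functions $\psi$ and $F$. Let $u_0$ be the free solution with the same data. Both $u$ and $u_0$ are bounded in $\H^1$. For $\Im z>0$, their Laplace transforms, defined by $\tilde u(z)=\int_0^\infty e^{izt}u(t)\,dt$, satisfy $\tilde u=(I-R(z)V)\tilde u_0$. Hence
\[
\norm{wP\tilde u(z)}_2\le\norm{wP\tilde u_0(z)}_2+C\norm{w\tilde u_0(z)}_2.
\]
Plancherel's theorem in $\Re z$ and the limit $\Im z\searrow0$ give
\[
\norm{wPu}_{L^2_tL^2_x}\le C\norm{u_0}_{L^2_tL^{q_1,2}_x}\le C\big(\norm\psi_2+\norm F_{L^{\tilde a'}_tL^{\tilde b'}_x}\big).
\]
So $VPu$ obeys the same bound in $L^2_tL^{p_1,2}_x$. Since $Pu$ solves the free equation with initial value $P\psi$ and source $VPu+PF$, the free estimates finish the proof. If $V\in\V(M,\delta,0)$, then $P=I$, and Theorem \ref{main} gives the stated dependence of the constant.
\end{proof}

\section{Optimality}\label{optimality}

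\begin{proof}[Proof of Proposition \ref{sharp}]
In each part it is enough to disprove the $L^p$-$L^q$ bound implied by \eqref{est}.

(1) The case $V=0$ forces $(p,q)\in\RR_{1/2}$; see \cite{Gut,KwLe}. So assume $\mu=\mu(\delta)<1/2$. By Hardy's inequality,
\[
V=-(1-\delta)\frac{(n-2)^2}{4|x|^2}
\]
lies in $\V(M,\delta,0)$ for some $M$. The function $|x|^{-\gamma}$ with $\gamma=\frac{n-2}2-\mu$ solves $-\Delta u+Vu=0$. Let $\chi\in C_0^\infty$ equal $1$ near $0$, and put $u=\chi|x|^{-\gamma}\in\H^1$. Then $(H+1)u$ lies in $L^2$ and has compact support, so it lies in $L^p$. But $u\notin L^q$ for $q\ge2n/(n-2-2\mu)$. The condition on $p$ follows by duality.

(2) Let $V=-n(n-2)(1+|x|^2)^{-2}$. The positive function $\psi=(1+|x|^2)^{-(n-2)/2}$ solves $-\Delta\psi+V\psi=0$, so $H\ge0$. With $\chi$ as above, put $u=\chi(t\,\cdot)\psi$ for small $t>0$. Then $\norm u_q\ge c$ and $|(H+t^2)u|\le Ct^2\psi1_{|x|<C/t}$. The bound at $z=-t^2$ would give
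\[
c\le C\big(t^{n/p-n/q}+t^{n-2-n/q}\big)\log(1/t).
\]
The right side tends to $0$ as $t\to0$, because $n/q<(n-1)/2\le n-2$.

(3) Choose $t_j>0$, $j\ge1$, with $t_j^{n/2}|\{U>t_j\}|\ge4^j$. Choose annuli $A_j=\{d_j<|x-x_j|<2d_j\}$ of measure $2^jt_j^{-n/2}$, such that the balls $B(x_j,2d_j)$ are disjoint and form a locally finite family. Put $V=\sum_jt_j1_{A_j}$. Since $|A_j|\le2^{-j}|\{U>t_j\}|$, the distribution function of $V$ is dominated by that of $U$.

Translate and rescale the $j$th ball to $B(0,2)$. There the potential becomes $T1_{1<|x|<2}$, with $T=t_jd_j^2\to\infty$. Let $\psi$ be the $L^2$-normalized Dirichlet ground state on $B(0,2)$ for this potential. Its eigenvalue $\lambda$ lies between the first Dirichlet eigenvalues of $-\Delta$ on $B(0,2)$ and on $B(0,1)$. Thus $\int_{|x|>1}|\psi|^2\le C/T$, and Caccioppoli's inequality gives $\int_{5/4<|x|<7/4}|\nabla\psi|^2\le C/T$.

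Take $\chi\in C_0^\infty(B(0,7/4))$ equal to $1$ on $B(0,5/4)$, and put $u=\chi\psi$ and $z=\lambda+iT^{-1/2}$. Then $|z|\sim1$ and $\norm u_q\ge c$, while $\norm{(H-z)u}_p\le CT^{-1/2}$. This contradicts the scale-invariant bound as $j\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BoMi} J.-M. Bouclet, H. Mizutani, {\it Uniform resolvent and Strichartz estimates for Schr\"odinger equations with critical singularities}, Trans. Amer. Math. Soc. \textbf{370} (2018), 7293--7333.
\bibitem{BPST} N. Burq, F. Planchon, J. G. Stalker, A. S. Tahvildar-Zadeh, {\it Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay}, Indiana Univ. Math. J. \textbf{53} (2004), 1665--1680.
\bibitem{Duy1} T. Duyckaerts, {\it Op\'erateur de Schr\"odinger avec potentiel singulier multi-polaire}, arXiv:math/0402392.
\bibitem{Duy2} T. Duyckaerts, {\it A singular critical potential for the Schr\"odinger operator}, Canad. Math. Bull. \textbf{50} (2007), 35--47.
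\bibitem{FrHe} R. Froese, I. Herbst, {\it Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.
\bibitem{GoSc} M. Goldberg, W. Schlag, {\it A limiting absorption principle for the three-dimensional Schr\"odinger equation with $L^p$ potentials}, Int. Math. Res. Not. (2004), no. 75, 4049--4071.
\bibitem{Gut} S. Guti\'errez, {\it Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. \textbf{328} (2004), 1--25.
\bibitem{Hab} B. Haberman, {\it Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys. \textbf{340} (2015), 639--659.
\bibitem{HYZ} S. Huang, X. Yao, Q. Zheng, {\it $L^p$-limiting absorption principle of Schr\"odinger operators and applications to spectral multiplier theorems}, Forum Math. \textbf{30} (2018), 43--55.
\bibitem{IoJe} A. D. Ionescu, D. Jerison, {\it On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. \textbf{13} (2003), 1029--1081.
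\bibitem{IoSc} A. D. Ionescu, W. Schlag, {\it Agmon--Kato--Kuroda theorems for a large class of perturbations}, Duke Math. J. \textbf{131} (2006), 397--440.
\bibitem{JeKe} D. Jerison, C. E. Kenig, {\it Unique continuation and absence of positive eigenvalues for Schr\"odinger operators} (with an appendix by E. M. Stein), Ann. of Math. \textbf{121} (1985), 463--494.
\bibitem{KaYa} T. Kato, K. Yajima, {\it Some examples of smooth operators and the associated smoothing effect}, Rev. Math. Phys. \textbf{1} (1989), 481--496.
\bibitem{KeTa} M. Keel, T. Tao, {\it Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.
\bibitem{KRS} C. E. Kenig, A. Ruiz, C. D. Sogge, {\it Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. \textbf{55} (1987), 329--347.
\bibitem{KiSh} D. Kinzebulatov, L. Shartser, {\it Schr\"odinger operators and unique continuation. Towards an optimal result}, arXiv:0902.0423.
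\bibitem{KoTa} H. Koch, D. Tataru, {\it Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. \textbf{267} (2006), 419--449.
\bibitem{KwLe} Y. Kwon, S. Lee, {\it Sharp resolvent estimates outside of the uniform boundedness range}, Comm. Math. Phys. \textbf{374} (2020), 1417--1467.
\bibitem{Lio} P.-L. Lions, {\it The concentration-compactness principle in the calculus of variations. The locally compact case, I}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 109--145.
\bibitem{LSV} V. Liskevich, Z. Sobol, H. Vogt, {\it On the $L_p$-theory of $C_0$-semigroups associated with second-order elliptic operators, II}, J. Funct. Anal. \textbf{193} (2002), 55--76.
\bibitem{MSZ} C. Miao, X. Su, J. Zheng, {\it The $W^{s,p}$-boundedness of stationary wave operators for the Schr\"odinger operator with inverse-square potential}, arXiv:2110.01969.
\bibitem{Miz} H. Mizutani, {\it Uniform Sobolev estimates for Schr\"odinger operators with scaling-critical potentials and applications}, Anal. PDE \textbf{13} (2020), 1333--1369; arXiv:1609.03253.
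\bibitem{MZZ} H. Mizutani, J. Zhang, J. Zheng, {\it Uniform resolvent estimates for Schr\"odinger operator with an inverse-square potential}, J. Funct. Anal. \textbf{278} (2020), 108350.
\bibitem{RoSc} I. Rodnianski, W. Schlag, {\it Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. \textbf{155} (2004), 451--513.
\bibitem{RoTa} I. Rodnianski, T. Tao, {\it Effective limiting absorption principles, and applications}, Comm. Math. Phys. \textbf{333} (2015), 1--95.
\bibitem{Wol1} T. H. Wolff, {\it A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. \textbf{2} (1992), 225--284.
\bibitem{Wol2} T. H. Wolff, {\it Note on counterexamples in strong unique continuation problems}, Proc. Amer. Math. Soc. \textbf{114} (1992), 351--356.
\end{thebibliography}
\end{document}
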